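# One control suffices: approximate controllability of Gross–Pitaevskii equations in arbitrary time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the energy-subcritical nonlinear Schrödinger equation on $\mathbb R^d$, with a single scalar bilinear control $\alpha(t)V(x)$, is globally approximately controllable in the energy space in every positive time. This holds for a generic $V\in C^1_0(\mathbb R^d)$ and for an explicit positive $V$. The same $V$ works for every subquadratic trap and every focusing or defocusing subcritical power. With $d+1$ controls, the conclusion holds for explicit analytic potentials.

## 1. Introduction

Consider
$$
i\partial_t\psi=H\psi+\lambda|\psi|^{2\sigma}\psi+\alpha(t)V(x)\psi,\qquad H=-\tfrac12\Delta+U(x),\qquad x\in\mathbb R^d. \tag{1}
$$
Throughout, $d\ge1$, $\lambda\in\mathbb R$, $\sigma>0$ and $(d-2)\sigma<2$. Potentials and controls are real. The trap $U$ is *subquadratic*: it is smooth and each derivative of order at least 2 is bounded. We write $\|\cdot\|$ for the $L^2$ norm. The energy space $\Sigma$ has norm $\|f\|_\Sigma=\|f\|+\|\nabla f\|+\|xf\|$.

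Hintermüller, Marahrens, Markowich and Sparber [HMMS] studied optimal control of (1) in $\Sigma$, for $V\in W^{1,\infty}$. They noted that the generic approximate controllability known for linear equations had no nonlinear counterpart. We prove such a counterpart, with no restriction on the time.

Call the equation **controllable** if the following holds. For all $T,\varepsilon>0$ and all $\psi_0,\psi_1\in\Sigma$ with $\|\psi_0\|=\|\psi_1\|$, there is a control in $C_c^\infty(0,T)$ for which the solution starting at $\psi_0$ exists on $[0,T]$ and
$$\|\psi(T)-\psi_1\|_\Sigma<\varepsilon .$$
Let $C^1_0$ be the Banach space of real $C^1$ functions that tend to zero at infinity together with their gradient. Put $\mathcal W=\{e^{-|x-x_0|^2/2}:x_0\in\mathbb Q^d\}$.

**Theorem 1.** *There is a dense $G_\delta$ set $\mathcal M\subset C^1_0$ such that (1) is controllable for every $V\in\mathcal M$ and all $U,\lambda,\sigma$ as above. The set $\mathcal M$ contains*
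$$
V_*(x)=\sum_{j\ge1}k_j^{-1-1/\sqrt j}\,w_j(x)\,(1+\cos k_jx_1),\qquad k_j=2^{j!},
$$
*where $(w_j)$ is any sequence in $\mathcal W$ in which every element occurs infinitely often.*

**Theorem 2.** *Equation (1), with $\alpha V$ replaced by $\sum_{j=1}^d\alpha_j(t)x_j+\alpha_{d+1}(t)e^{-|x|^2/2}$, is controllable.*

Both theorems cover the three-dimensional Gross–Pitaevskii equation, states with vortices, and data that would blow up without control.

Theorem 1 also identifies what the optimal controls of [HMMS] achieve when control is cheap. Let $A:\Sigma\to L^2$ be bounded and symmetric. Let $J_*(\gamma_1,\gamma_2)$ be the infimum, over $\alpha\in H^1(0,T)$ with $\alpha(0)=\alpha_0$, of
$$
\langle\psi(T),A\psi(T)\rangle^2+\int_0^T\dot\alpha^2\Big(\gamma_1\Big(\int V|\psi|^2dx\Big)^2+\gamma_2\Big)dt .
$$

**Corollary 3.** *Let $V\in\mathcal M$, $\lambda\ge0$, $T>0$, and $\psi_0\in\Sigma$ with $\|\psi_0\|=1$. As $\gamma_1,\gamma_2\downarrow0$,*
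$$J_*(\gamma_1,\gamma_2)\to\inf\{\langle f,Af\rangle^2:f\in\Sigma,\ \|f\|=1\}.$$

### Previous results

*Linear equations, large time.* With one control and discrete spectrum, approximate controllability is generic. This is due to Chambrion, Mason, Sigalotti and Boscain [CMSB], Mason and Sigalotti [MS], and Nersesyan [N1].

*Linear equations, small time.* Beauchard and Pozzoli gave the first examples on $\mathbb R^d$, with two controls [BP1] and with the $d+1$ controls of Theorem 2 [BP2]. For certain control potentials, a positive minimal time is necessary [BCT, BBS]. The one-control example in [BCC] replaces the Laplacian by $|\Delta|^s$ with $s>5/2$.

*Nonlinear equations.* Small-time control of the phase is due to Duca and Nersesyan [DN] and Duca and Pozzoli [DP]. Beauchard, Carles and Pozzoli [BCP] proved small-time $L^2$ approximate controllability for the logarithmic nonlinearity, with the controls of Theorem 2.

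For power nonlinearities, Nersesyan [N2] recently proved approximate controllability in $H^s(\mathbb T^d)$ between nowhere vanishing states, with $2d+1$ controls. On the circle he removed the nonvanishing condition, and obtained exact controllability with five controls [N3]. Buffe, Duca and Robert [BDR] obtained exact controllability on the circle for a class of nonvanishing states, also with five controls.

### What is new

To my knowledge, Theorem 1 is the first global approximate controllability result in each of the following settings:

- a nonlinear Schrödinger equation with one bilinear control, even in large time;
- a Schrödinger equation with drift $-\frac12\Delta+U$ and one control in arbitrarily small time, even for $\lambda=0$ and in the $L^2$ norm;
- a power nonlinearity and arbitrary states in dimension $d\ge2$, with any finite number of bilinear controls.

The proof of Theorem 1 uses the fine structure of a generic $C^1$ function. It does not decide whether a single smooth $V$ can suffice. For the obstructions to exact controllability, see [BMS, CT].

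### Method

For smooth $V$, a rapidly oscillating control produces a nonnegative multiple of $|\nabla V|^2$ as an effective potential. Its sign cannot be chosen.

Suppose instead that $V$ contains a faint lattice $w(x)\cos kx_1$, and modulate $\alpha$ slightly above or below the frequency $k^2/2$. The resulting light shift is a multiple of $w^2$ of either sign, and it dominates the effect of the rest of $V$. One control can thus address infinitely many potentials, selected by frequency. That rough potentials allow quadratic terms of both signs was used for local control in [BMP].

The difficulty is to justify this in the energy norm, for data that lie only in $\Sigma$. We do so in Section 3. In Section 4 we pass from phases to the Fourier transform, and then to reflections, so zeros of the state play no role. The semigroup of reachable operators and the use of dilations to contract time come from [BP1].

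## 2. Preliminaries

Write $D=-i\nabla$ and $F(z)=|z|^{2\sigma}z$. Fix an even $\theta\in C_c^\infty(-1,1)$ with $0\le\theta\le1$ and $\theta=1$ on $[-\frac12,\frac12]$. Fix a real $b\in C_c^\infty(0,1)$ with $\int b^2=1$.

### 2.1 Standard estimates

Set $r=2\sigma+2$ and $2/q=d\sigma/r<1$. On an interval $[0,\tau]$, let
$$\mathcal X=L^\infty L^2\cap L^qL^r,\qquad \mathcal X'=L^1L^2+L^{q'}L^{r'}.$$
For a normed space $\mathcal E$ and $K\ge1$, put
$$\|v\|_{\mathcal E,K}=K\|v\|_{\mathcal E}+\|\nabla v\|_{\mathcal E}+\|xv\|_{\mathcal E}.$$
We have $H^1\subset L^r$, and Hölder's inequality gives
$$
\|F(v)\|_{\mathcal X',K}\le C\tau^{1-2/q}\|v\|_{L^\infty L^r}^{2\sigma}\|v\|_{L^qL^r,K}. \tag{2}
$$

We use three known results.

**Strichartz estimates** [F, KT, Car]. Let $P(t,x)$ be locally bounded and subquadratic in $x$, uniformly for $t\in[0,1]$. The propagator of $-\frac12\Delta+P$ is unitary and preserves Schwartz functions. Solutions of $(i\partial_t+\frac12\Delta-P)v=G$ satisfy $\|v\|_{\mathcal X}\le C(\|v(0)\|+\|G\|_{\mathcal X'})$. The constant depends only on the bounds for the derivatives of $P$ of order at least 2, since lower-order terms disappear in the frame of a classical trajectory.

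**Local well-posedness** (Kato's method; see [Caz, Car]). Add to such a $P$ a potential in $L^1_tW^{1,\infty}_x$. The nonlinear equation has a unique maximal solution, continuous in $\Sigma$, with $\|\psi\|_{\mathcal X,1}$ finite on compact intervals. It conserves mass and continues as long as it stays bounded in $\Sigma$. On compact intervals of existence it depends continuously on the datum and on the added potential. We write $\Phi_t$ for the flow of (1) with zero control.

**Calderón–Vaillancourt theorem** [Fol, Chapter 2]. Let $\mathrm{Op}(a)f=(2\pi)^{-d/2}\int e^{ix\cdot\xi}a(x,\xi)\hat f(\xi)\,d\xi$. There is an integer $n_d$ such that $\|\mathrm{Op}(a)\|_{L^2\to L^2}\le C\|a\|_{C^{n_d}}$. Since
$$
[\partial_j,\mathrm{Op}(a)]=\mathrm{Op}(\partial_{x_j}a),\qquad [x_j,\mathrm{Op}(a)]=\mathrm{Op}(i\partial_{\xi_j}a), \tag{3}
$$
we also have $\|\mathrm{Op}(a)\|_{\Sigma\to\Sigma}\le C\|a\|_{C^{n_d+1}}$.

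We need a Strichartz estimate whose constant grows only polynomially with the potential.

**Lemma 4.** *Let $\tau\le1$ and $B,K\ge1$. Let $P=P_1+P_2$ be as in the Strichartz estimate. Assume that on $[0,\tau]$*
$$
\tau^{1+|\gamma|/2}|\partial_x^\gamma P_1|\le C_\gamma\quad(|\gamma|\ge2),\qquad \int_0^\tau\|P_2\|_\infty\,dt\le B,
$$
*and that $|\nabla P|\le p_0(t)+p_1(t)|x|$, where $\int p_0\le C_0K$ and $\int p_1\le C_0$. Then solutions of $(i\partial_t+\frac12\Delta-P)v=G$ satisfy*
$$\|v\|_{\mathcal X,K}\le CB^2\big(\|v(0)\|_{L^2,K}+\|G\|_{\mathcal X',K}\big),$$
*with $C$ independent of $\tau,B,K$. The same bound holds on each $[0,t]\subset[0,\tau]$.*

*Proof.* After rescaling $(t,x)$ by $(\tau,\sqrt\tau)$, the Strichartz estimate for $P_1$ has a uniform constant. Treating $P_2v$ as a source gives
$$\|v\|_{\mathcal X}\le C\big(\|G\|_{\mathcal X'}+B\|v\|_{L^\infty L^2}\big). \tag{4}$$
By unitarity, homogeneous solutions therefore satisfy $\|v\|_{\mathcal X}\le CB\|v(0)\|$. By duality, if $G=G_1+G_2$ then
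$$\|v(t)\|\le\|v(0)\|+CB\|G_1\|_{\mathcal X'}+\int_0^t\|G_2\|.$$
Apply this to $v$, $\nabla v$ and $xv$, whose sources are $G$, $\nabla G+v\nabla P$ and $xG+\nabla v$. Gronwall's lemma gives
$$\|v\|_{L^\infty L^2,K}\le CB\big(\|v(0)\|_{L^2,K}+\|G\|_{\mathcal X',K}\big).$$
Now apply (4) to the same three functions. ∎

### 2.2 Reachability

For $t\ge0$, write $\psi\to_t\psi'$ if, for each $\varepsilon>0$, some control in $C_c^\infty(0,T)$ with $|T-t|<\varepsilon$ steers $\psi$ to within $\varepsilon$ of $\psi'$ in $\Sigma$ at time $T$. This relation has three properties.

- $\psi\to_t\Phi_t\psi$ whenever the right side exists.
- If $\psi\to_t\psi'\to_{t'}\psi''$, then $\psi\to_{t+t'}\psi''$. To see this, choose the second control first and use continuous dependence.
- If $\psi\to_{t_n}\psi_n$, where $t_n\to t$ and $\psi_n\to\psi'$ in $\Sigma$, then $\psi\to_t\psi'$.

Let $\mathcal G$ be the set of bounded linear operators $G$ on $\Sigma$ such that $\psi\to_0G\psi$ for every $\psi\in\Sigma$. It is closed under products and under strong limits of sequences.

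### 2.3 The potentials

Call $V\in W^{1,\infty}$ **multiscale** if, for every $w\in\mathcal W$ and every integer $n\ge1$, there are $k\ge n$, $\eta\in[k^{-1/n},1]$ and a real $S\in C_b^\infty$ such that
$$
\|S\|_{C^n}\le k^{1/n},\qquad \|V-S-\eta k^{-1}w\cos kx_1\|_{W^{1,\infty}}<k^{-3}. \tag{5}
$$
Let $\mathcal M$ be the set of multiscale elements of $C_0^1$.

For fixed $w$ and $n$, the condition on $V$ is open. It is dense in $C^1_0$: take any $S\in C_c^\infty$, set $\eta=k^{-1/n}$, and let $k\to\infty$. By Baire's theorem, $\mathcal M$ is a dense $G_\delta$.

For $V_*$, choose a large $j$ with $w_j=w$, and set $k=k_j$ and $\eta=k^{-1/\sqrt j}$. Let $S$ be the sum of the first $j-1$ terms and $\eta k^{-1}w$. Then $\|S\|_{C^n}\le C_nj\,k^{n/j}$, and the tail of the series is $O(k^{-\sqrt{j+1}})$ in $C^1$. Hence $V_*\in\mathcal M$.

## 3. One control generates phases

**Proposition 5.** *If $V$ is multiscale, then $e^{-icw^2}\in\mathcal G$ for all $w\in\mathcal W$ and $c\in\mathbb R$.*

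The proof occupies this section. Fix $w$, $c\neq0$ and $\psi_0\in\Sigma$. By (5), along a sequence $k\to\infty$ we have
$$V=S+V_k+R,\qquad V_k=\eta k^{-1}w\cos kx_1,\qquad \|R\|_{W^{1,\infty}}\le k^{-3}.$$
Moreover $\eta^{-1}$ and each fixed norm $\|S\|_{C^n}$ are at most $k^{o(1)}$. This notation means $O(k^\varepsilon)$ for every $\varepsilon>0$. All limits below are along this sequence, $k$ is large, and constants do not depend on $k$.

### 3.1 The pulse

Fix an integer $Q>(6\sigma+7)/(1-2/q)$, so that $Q\ge8$. Set
$$
h=k^{-1/Q},\quad \tau=(hk)^{-2},\quad K=k/h,\quad \Lambda=1+\|S\|_{C^{n_d+3}},\quad \delta_0=\frac{\eta^2}{\Lambda^2\log k}.
$$
Then $k\tau\to0$, $\delta_0\to0$ and $\delta_0^{-1}\le k^{o(1)}$.

Let the detuning $\delta$ have the sign of $c$ and satisfy $\delta_0\le|\delta|\le2\delta_0$. We choose it in §3.3; all other estimates are uniform in $\delta$. Define
$$
\nu=\tfrac12+\delta,\qquad\omega=\nu k^2,\qquad \mu=\frac{\sqrt{8c\,\delta(1+\delta)}}{\eta\nu}. \tag{6}
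$$
Note that $\mu\Lambda\to0$. The control on $[0,\tau]$ is
$$\alpha=\beta',\qquad\beta(t)=\mu hk\,b(t/\tau)\sin\omega t .$$
Explicitly, $\alpha=\mu hk^3(\nu b\cos\omega t+h^2b'\sin\omega t)$, with $b,b'$ evaluated at $t/\tau$. Consequently
$$
\int_0^\tau|\alpha|\le K,\qquad \int_0^\tau\|\alpha V_k\|_\infty\le h^{-1},\qquad |\beta|\,\|S\|_{C^3}\le hk. \tag{7}
$$

Let $\mathcal U(t)$ be the linear propagator of $H+\alpha(S+V_k)$ from time 0. Lemma 4 applies to it with $P_1=U+\alpha S$, $P_2=\alpha V_k$ and $B=h^{-1}$. Indeed, $\tau^2k^{3+o(1)}\to0$, and $\nabla(S+V_k)=\nabla(V-R)$ is uniformly bounded.

The substitution $u=e^{-i\beta S}v$ is the identity at $t=0$ and $t=\tau$. It turns this linear equation into
$$
i\partial_tv=\widetilde Hv,\qquad\widetilde H=\tfrac12(D-\beta\nabla S)^2+U+\alpha V_k. \tag{8}
$$

### 3.2 A bound without loss

An arbitrary datum in $\Sigma$ cannot be regularized with a rate. We therefore need an estimate that loses no power of $h$.

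**Lemma 6.** *For all $f\in\Sigma$, $\ \|\mathcal U(\tau)f\|_\Sigma\le C\|f\|_{L^2,k}$.*

*Proof.* We may take $f$ Schwartz. Let $v$ solve (8) with $v(0)=f$, and put $Y=\sup_{[0,\tau]}\|v\|_{L^2,k}$. For an operator family $G(t)$, set $G^\sharp=i\dot G+[G,\widetilde H]$. By unitarity,
$$\|G(t)v(t)\|\le\|G(0)f\|+\int_0^t\|G^\sharp v\|. \tag{9}$$
Call an operator *harmless* if it maps $v(t)$ to a function of norm at most $C(h^2k^3\|f\|+kY)$. A harmless $G^\sharp$ contributes at most $Ck\|f\|+o(1)Y$ to (9).

Write $\widetilde H=\frac12D^2+\mathcal T+U+P$, where $P=\alpha V_k$ and
$$\mathcal T=-\mathbf a\cdot D+\mathcal T_0,\qquad \mathbf a=\beta\nabla S,\qquad \mathcal T_0=\tfrac i2\operatorname{div}\mathbf a+\tfrac12|\mathbf a|^2 .$$
By (7), $\|\mathbf a\|_{C^1}\le Chk$ and $\|\mathcal T_0\|_{C^1}\le Ch^2k^2$. Also
$$
P=hk^2w\sum_{m,n=\pm1}p_m(t)\,e_{mn},\qquad e_{mn}=e^{i(m\omega t+nkx_1)},
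$$
with $|p_m|\le C$ and $|\dot p_m|\le Ch^2k^2$. It follows that $x_j^\sharp$ is harmless for all $j$, and $D_j^\sharp$ is harmless for $j\ge2$. Only $D_1$ needs a correction.

If $z$ ranges over a bounded subset of $H^3(\mathbb R)$, Fourier inversion writes $z(D_1/k)$ as an integral of translations. For Lipschitz functions $\varphi$ this gives
$$
\|[z(D_1/k),\varphi]v\|\le Ck^{-1}\|\nabla\varphi\|_\infty\|v\|,\qquad \|[z(D_1/k),U]v\|\le Ck^{-1}\|\langle x\rangle v\|. \tag{10}
$$

Choose a smooth $g$ with $g(\rho)=0$ for $|\rho|\le3$ and $g(\rho)=\rho$ for $|\rho|\ge4$. Put $G_0=kg(D_1/k)$ and $g_n(\rho)=g(\rho+n)-g(\rho)$. Since $g(\rho)-\rho$ has compact support, (10) shows that
$$
G_0^\sharp=hk^3w\sum_{m,n=\pm1}p_me_{mn}\,g_n(D_1/k)+\text{harmless terms}. \tag{11}
$$
The functions $g_{\pm1}$ are bounded with all their derivatives and vanish on $[-2,2]$. Hence
$$z_{mn}(\rho)=\frac{g_n(\rho)}{m\nu+n\rho+\frac12}$$
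is uniformly bounded in $H^3(\mathbb R)$. Define
$$Z=hk\,w\sum_{m,n=\pm1}p_me_{mn}\,z_{mn}(D_1/k).$$
We have
$$i\partial_te_{mn}+[e_{mn},\tfrac12D^2]=-k^2e_{mn}\big(m\nu+nD_1/k+\tfrac12\big).$$
So the corresponding part of $Z^\sharp$ cancels the sum in (11). Applied to $v$, the remaining parts of $Z^\sharp$ have the following bounds.

| Term | Bound |
|---|---|
| terms containing $\dot p_m$ | $Ch^3k^3\lVert f\rVert$ |
| terms containing $[w,D^2]$ | $ChkY$ |
| $[Z,P]$, $\ [Z,\mathcal T_0]$, $\ \mathbf a\cdot[Z,D]$ | $Ch^2k^3\lVert f\rVert$ |
| $[Z,\mathbf a]\cdot D$, by (10) | $Ch^2kY$ |
| $[Z,U]$, by (10) | $ChY$ |

Thus $(G_0+Z)^\sharp$ is harmless. Moreover $G_0+Z-D_1$ has norm $O(k)$ on $L^2$. Applying (9) to $G_0+Z$, to $D_j$ for $j\ge2$, and to each $x_j$, we obtain $Y\le C\|f\|_{L^2,k}+o(1)Y$. ∎

### 3.3 Choosing the detuning

Set $N=2Q+1$. For $\rho\in\mathbb R^d$, define
$$
\zeta(\rho)=\theta(8N|\rho|)\prod_{0<|n|\le N}\Big(1-\theta\Big(\frac{\rho_1-n\delta}{\delta_0^4}\Big)\Big),\qquad d_{mn}(\rho)=m\nu+n\rho_1+\frac{n^2}2 .
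$$
Then $\zeta=1$ for $|\rho|\le\delta_0/2$. On $\operatorname{supp}\zeta$,
$$
|d_{mn}|\ge\delta_0^4/2\qquad\text{for integers }|m|,|n|\le N,\ (m,n)\ne(0,0). \tag{12}
$$
Indeed, $d_{mn}=\frac12(m+n^2)+m\delta+n\rho_1$. This has modulus at least $\frac14$ unless $m=-n^2$, in which case it equals $n(\rho_1-n\delta)$.

**Lemma 7.** *One can choose $\delta=\delta(k)$ so that $f_k=\theta(|x|/k)\,\zeta(D/k)\psi_0$ satisfies $\|\psi_0-f_k\|_{L^2,k}\to0$.*

*Proof.* Convergence in $\Sigma$ holds for any choice of $\delta$. This follows from dominated convergence and (3), because $k\delta_0^4\to\infty$.

Since $\psi_0\in\Sigma$, its mass in $\{|x|\ge k/2\}$ and its Fourier mass in $\{|\xi|\ge k/(16N)\}$ are $o(k^{-2})$. It remains to bound
$$I(\delta)=k^2\sum_{0<|n|\le N}\int_{|\xi_1/k-n\delta|\le\delta_0^4}|\hat\psi_0|^2\,d\xi .$$
On these slabs, $k^2\le4\delta_0^{-2}|\xi|^2$. A given $\xi$ belongs to the $n$-th slab only for $\delta$ in a set of measure at most $2\delta_0^4$. So the mean of $I$ over the allowed interval, which has length $\delta_0$, is at most $C\delta_0\|\nabla\psi_0\|^2\to0$. Choose $\delta$ at which $I$ does not exceed its mean. ∎

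### 3.4 Evolution of a nonresonant plane wave

Omit $U$ from (8) for the moment. For $\rho=\xi/k\in\operatorname{supp}\zeta$, we look for solutions
$$e^{i(x\cdot\xi-t|\xi|^2/2)}\chi(s,x,\vartheta,y;\rho),\qquad s=t/\tau,\quad\vartheta=\omega t,\quad y=kx_1,$$
with $\chi$ being $2\pi$-periodic in $\vartheta$ and $y$. After division by $k^2$, the equation becomes $L\chi=0$, where
$$
\begin{aligned}
L={}&\nu D_\vartheta+h^2D_s+\tfrac12\big(\rho+e_1D_y+h^QD_x-h\mu b\sin\vartheta\,\nabla S\big)^2-\tfrac12|\rho|^2\\
&+h\mu\eta\,(\nu b\cos\vartheta+h^2b'\sin\vartheta)\,w\cos y .
\end{aligned}
$$
Collecting the explicit powers of $h$, write $L=\sum_{j=0}^{2Q}h^jL_j$. Then
$$
\begin{aligned}
L_0&=\nu D_\vartheta+\rho_1D_y+\tfrac12D_y^2,\\
L_1&=\mu b\,\big[\eta\nu w\cos\vartheta\cos y-\sin\vartheta\,(\rho\cdot\nabla S+\partial_1S\,D_y)\big],\\
L_2&=D_s+\tfrac12\mu^2b^2\sin^2\!\vartheta\,|\nabla S|^2 .
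\end{aligned}
$$
Each $L_j$ raises the trigonometric degree in $\vartheta$, and in $y$, by at most $j$.

Let $\Pi$ denote the mean in $(\vartheta,y)$, and let $\Pi^\perp=1-\Pi$. The operator $L_0$ multiplies $e^{i(m\vartheta+ny)}$ by $d_{mn}$. By (12), it is invertible on mean-zero trigonometric polynomials of degree at most $N$ in each variable.

We have $\Pi L_1\Pi=0$. Since $L_1$ is symmetric in $(\vartheta,y)$, the operator $\Pi L_1L_0^{-1}L_1\Pi$ is multiplication by $\sum|l_{mn}|^2/d_{mn}$, where $l_{mn}$ are the Fourier coefficients of $L_11$. The terms $(m,n)=(\pm1,0)$ cancel. Therefore
$$\Pi L_2\Pi-\Pi L_1L_0^{-1}L_1\Pi=D_s+b(s)^2E(x,\rho)$$
on the range of $\Pi$, where $E$ is the real function
$$
E=\tfrac14\mu^2|\nabla S|^2+\tilde c(\rho)\,w^2,\qquad \tilde c(\rho)=-\frac{(\mu\eta\nu)^2}{16}\sum_{m,n=\pm1}\frac1{d_{mn}(\rho)} .
$$
At $\rho=0$ we have $d_{1,\pm1}=1+\delta$ and $d_{-1,\pm1}=-\delta$. By (6),
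$$\tilde c(0)=\frac{(\mu\eta\nu)^2}{8\delta(1+\delta)}=c. \tag{13}$$

We now solve $\sum_jL_j\chi_{l-j}=0$ for $0\le l<N$, with $\chi_l=0$ for $l<0$. The mean-zero part of the $l$-th equation is
$$\Pi^\perp\chi_l=-L_0^{-1}\Pi^\perp\sum_{j\ge1}L_j\chi_{l-j}. \tag{14}$$
The means of the equations of order 0 and 1 then vanish automatically. Substitute (14), for the indices $l$ and $l+1$, into the mean of the equation of order $l+2$. This gives
$$(D_s+b^2E)\,\Pi\chi_l=\text{a linear expression in }\chi_0,\dots,\chi_{l-1}. \tag{15}$$
Equations (14) and (15) define the $\chi_l$ recursively, with initial values $\Pi\chi_0=1$ and $\Pi\chi_l=0$ for $l\ge1$ at $s=0$. By induction:

1. $\chi_l$ has degree at most $l$ in each of $\vartheta,y$, so every use of $L_0^{-1}$ is legitimate.
2. Each fixed derivative of $\chi_l$ in $(s,x,\vartheta,y,\rho)$ is bounded by $k^{o(1)}$. This uses (12) and the fact that the integrating factor in (15) has modulus one.
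3. $\Pi^\perp\chi_l=0$ near $s=0$ and $s=1$. There $b\equiv0$, so all $L_j$ commute with $\Pi$.

Put $\chi=\sum_{l<N}h^l\chi_l$. Since $\chi_0=\exp(-iE\int_0^sb^2)$ and $k^2h^N=h$, we get
$$
\chi|_{s=0}=1,\qquad \chi|_{s=1}=e^{-iE}+O(hk^{o(1)}),\qquad k^2L\chi=O(hk^{o(1)}). \tag{16}
$$
The bounds hold with any fixed number of derivatives, and $\chi|_{s=1}$ does not depend on $(\vartheta,y)$.

### 3.5 An approximate linear solution

Set $\Gamma(t,x)=\theta(|x|/k)e^{-itU(x)}$ and
$$
u_0(t,x)=\frac{e^{-i\beta S}\,\Gamma}{(2\pi)^{d/2}}\int e^{i(x\cdot\xi-t|\xi|^2/2)}\,\chi\Big(\frac t\tau,x,\omega t,kx_1;\frac\xi k\Big)\,\zeta\Big(\frac\xi k\Big)\hat\psi_0(\xi)\,d\xi .
$$
Then $u_0(0)=f_k$. Let $\mathcal R=(i\partial_t-H-\alpha(S+V_k))u_0$.

**Lemma 8.** *Uniformly on $[0,\tau]$,*
$$
\|u_0\|_{L^r}\le k^{o(1)},\qquad \|u_0\|_{L^2,K}+\|u_0\|_{L^r,K}\le Kk^{o(1)},\qquad \|\mathcal R\|_{L^2,K}\le h^{-2}Kk^{o(1)} .
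$$
*Moreover $u_0(\tau)\to e^{-icw^2}\psi_0$ in $\Sigma$.*

*Proof.* Call a *profile* any sum $\sum_{|n|\le C}e^{inkx_1}\mathrm{Op}(a_n)\psi_0$ in which $a_n$ is supported in $\{|x|,|\xi|\le k\}$ and each derivative of $a_n$ is bounded by $k^{o(1)}$. By Calderón–Vaillancourt and $H^1\subset L^r$, a profile has norm at most $k^{o(1)}$ in $L^2\cap L^r$. If $z$ is a profile, so are $k^{-1}\partial_jz$ and $k^{-1}x_jz$.

On $[0,\tau]$, each $x$-derivative of $\Gamma$ of positive order is $O(k\tau)$. The same is true of the $\xi$-derivatives of $e^{-it|\xi|^2/2}$ for $|\xi|\le k$. Thus $e^{i\beta S}u_0$ is a profile.

Since $i\partial_t\Gamma=U\Gamma$, the error $e^{i\beta S}\mathcal R$ comes only from $k^2L\chi$ and from
$$[\tfrac12(D-\beta\nabla S)^2,\Gamma]=(D\Gamma)\cdot(D-\beta\nabla S)+\tfrac12(D^2\Gamma).$$
By (16), it is $k^2\tau=h^{-2}$ times a profile. The three bounds follow, because $|\beta\nabla S|\le k$.

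At the final time, (16) gives
$$u_0(\tau)=\Gamma(\tau)\,\mathrm{Op}(a)g+o(1)\quad\text{in }\Sigma,\qquad a=\zeta(\xi/k)e^{-iE(x,\xi/k)},\quad g=e^{i\tau\Delta/2}\psi_0 .$$
Multiplication by $\Gamma(\tau)$ is uniformly bounded on $\Sigma$ and tends strongly to the identity. Split $g=g_1+g_2$, with $g_1=\theta(2|D|/\sqrt k)g$. Then $g_1\to\psi_0$ and $g_2\to0$ in $\Sigma$, and $\|g_2\|\le Ck^{-1/2}$.

For $|\xi|\le\sqrt k$ we have $\zeta(\xi/k)=1$, and $\tilde c(\xi/k)=c+O(k^{-1/2+o(1)})$ by (13). Together with $\mu\Lambda\to0$, this shows that
$$(a-e^{-icw^2})\,\theta(|\xi|/\sqrt k)\to0\quad\text{in }C^{n_d+1}.$$
Hence $\mathrm{Op}(a)g_1\to e^{-icw^2}\psi_0$ in $\Sigma$.

On $L^2$, $\mathrm{Op}(a)$ is unitarily equivalent to the operator with symbol $a(x/\sqrt k,\sqrt k\,\xi)$. That symbol has modulus at most one, and its derivatives of positive order tend to zero. So $\mathrm{Op}(a)$ is uniformly bounded on $L^2$. By (3),
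$$\|\mathrm{Op}(a)g_2\|_\Sigma\le C\|g_2\|_\Sigma+k^{o(1)}\|g_2\|\to0 .\qquad∎$$

### 3.6 The nonlinear equation

Let $\psi$ be the maximal solution of (1) with datum $\psi_0$ and control $\alpha$. Write
$$\psi=u_0+u_1+u_2,\qquad u_1(t)=\mathcal U(t)(\psi_0-f_k).$$
Lemmas 6 and 7 give $\|u_1(\tau)\|_\Sigma\to0$. Lemmas 4 and 7 give $\|u_1\|_{\mathcal X,K}\le Ch^{-3}$. The last term satisfies
$$
\big(i\partial_t-H-\alpha(S+V_k)\big)u_2=\lambda F(\psi)+\alpha R\psi-\mathcal R,\qquad u_2(0)=0 .
$$

Suppose that $\|u_2\|_{\mathcal X,K}\le1$ on some $[0,t]\subset[0,\tau]$. By Lemma 8 and the inequality $k\tau^{1/q}\ge1$, on this interval
$$
\|\psi\|_{L^\infty L^r}\le Ch^{-3},\qquad\|\psi\|_{L^qL^r,K}\le Ch^{-3}k\tau^{1/q},\qquad\|\psi\|_{L^\infty L^2,K}\le Ch^{-3}k .
$$
Using (2), (7) and Lemma 8, we deduce
$$
\begin{aligned}
\|F(\psi)\|_{\mathcal X',K}&\le Ch^{-6\sigma-3}k\tau^{1-1/q}\le Ch^{-6\sigma-5}k^{-(1-2/q)},\\
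\|\alpha R\psi\|_{\mathcal X',K}&\le CKk^{-3}\,h^{-3}k=Ch^{-4}k^{-1},\\
\|\mathcal R\|_{\mathcal X',K}&\le h^{-5}k^{-1+o(1)}.
\end{aligned}
$$
Lemma 4 now yields
$$\|u_2\|_{\mathcal X,K}\le Ch^{-6\sigma-7}k^{-(1-2/q)},$$
which tends to zero by the choice of $Q$. By continuity in $t$ and the continuation criterion, $\psi$ exists on $[0,\tau]$ and this bound holds there.

Therefore $\psi(\tau)\to e^{-icw^2}\psi_0$ in $\Sigma$. Since $\tau\to0$, Proposition 5 is proved. ∎

## 4. From phases to all states

This section applies to the systems of both theorems.

**Proposition 9.** *Suppose that, for some $\kappa>0$, we have $e^{ic\varphi}\in\mathcal G$ for every $c\in\mathbb R$ and every rational translate $\varphi$ of $e^{-\kappa|x|^2}$. Then the system is controllable.*

Propositions 5 and 9, together with §2.3, prove Theorem 1.

### 4.1 Short uncontrolled flights

For $\ell\in(0,\infty)^d$, let
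$$\mathcal D_\ell f=\Big(\prod\ell_j\Big)^{-1/2}f(x_1/\ell_1,\dots,x_d/\ell_d).$$
Given also $\kappa,v\in\mathbb R^d$, put
$$M(t)=e^{it\Delta/2}\,e^{i(v\cdot x+\frac12\sum\kappa_jx_j^2)}\,\mathcal D_\ell,\qquad \ell_*=\max(1,\ell_1,\dots,\ell_d).$$

**Lemma 10.** *Suppose that, along a sequence of parameters $(\tau,\ell,\kappa,v)$,*
$$C^{-1}\le1+\kappa_j\tau\le C,\qquad\tau|v|\le C,\qquad\tau\le C\ell_j^2,\qquad\tau\ell_*^2\to0,$$
$$\epsilon_*:=|\lambda|\,\tau^{1-2/q}\Big(\prod\ell_j\Big)^{-\sigma^2/(\sigma+1)}\to0 .$$
*Then, for each $f\in\Sigma$, the state $\Phi_\tau(M(0)f)$ is eventually defined, and $M(\tau)^{-1}\Phi_\tau(M(0)f)\to f$ in $\Sigma$.*

*Proof.* Let $\psi(t)=\Phi_t(M(0)f)$. For $Z\in\{1,x_j,D_j\}$, put $Z(t)=M(t)ZM(t)^{-1}$. These operators commute with $i\partial_t+\frac12\Delta$. Explicitly,
$$x_j(t)=\frac{x_j-tD_j}{\ell_j},\qquad D_j(t)=\ell_j\big((1+\kappa_jt)D_j-\kappa_jx_j-v_j\big),$$
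$$x_j=\ell_j(1+\kappa_jt)\,x_j(t)+\frac t{\ell_j}D_j(t)+tv_j. \tag{17}$$

Let $n(t)=\sum_Z\|Z(t)\psi(t)\|$. By (17),
$$\|[Z(t),U]\psi\|\le C\ell_*\|\langle x\rangle\psi\|\le C\ell_*^2\,n(t).$$
Each $Z(t)$ is either a multiplication operator or a multiple of some $D_j$ conjugated by a phase. Gauge invariance of $F$ therefore gives $|Z(t)F(\psi)|\le C|\psi|^{2\sigma}|Z(t)\psi|$. Also $\ell_j\big|\partial_j|\psi|\big|\le C|D_j(t)\psi|$, so Sobolev's inequality after rescaling gives
$$\|\psi(t)\|_{L^r}^{2\sigma}\le C\Big(\prod\ell_j\Big)^{-\sigma^2/(\sigma+1)}n(t)^{2\sigma}.$$

Now use the equation
$$(i\partial_t-H)Z(t)\psi=[Z(t),U]\psi+\lambda Z(t)F(\psi).$$
With $Y=\sum_Z\|Z(\cdot)\psi\|_{\mathcal X}$, its right side has $\mathcal X'$ norm at most $C(\tau\ell_*^2Y+\epsilon_*Y^{2\sigma+1})$. The Strichartz estimate and a continuity argument give existence on $[0,\tau]$, a uniform bound on $Y$, and
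$$Z(\tau)\psi(\tau)=e^{-i\tau H}M(0)Zf+o(1)\quad\text{in }L^2.$$

For Schwartz $g$, Duhamel's formula and (17) give
$$\|e^{-i\tau H}M(0)g-M(\tau)g\|\le\int_0^\tau\|UM(t)g\|\,dt\le C_g\tau\ell_*^2\to0.$$
By unitarity, the left side tends to zero for all $g\in L^2$. Hence $ZM(\tau)^{-1}\psi(\tau)\to Zf$ in $L^2$ for each $Z$. ∎

### 4.2 Proof of Proposition 9

**Step 1: all subquadratic phases.** The subquadratic $\varphi$ such that $e^{ic\varphi}\in\mathcal G$ for all $c$ form a vector space. Suppose that $\varphi_n\to\varphi$ in $C^1_{\rm loc}$, with $|\nabla\varphi_n|\le C\langle x\rangle$. Then $e^{ic\varphi_n}\to e^{ic\varphi}$ strongly on $\Sigma$, by dominated convergence.

The rational translates of a Gaussian span a dense subspace of the Schwartz space. Indeed, a tempered distribution that annihilates them has zero convolution with the Gaussian, and so vanishes. Our vector space therefore contains all real Schwartz functions. Approximating $\varphi$ by $\theta(|x|/n)\varphi$, we see that it contains every subquadratic $\varphi$, including the constants.

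**Step 2: dilations.** Fix $a\in(0,\infty)^d$. Apply Lemma 10 with $\ell_j=1$, $v=0$, $\kappa_j=(a_j-1)/\tau$ and $\tau\to0$. The lens identity for the free equation reads
$$e^{-\frac i2\sum\kappa_jx_j^2/a_j}M(\tau)=\mathcal D_a\exp\Big(\frac{i\tau}2\sum a_j^{-1}\partial_j^2\Big).$$
So a quadratic phase, a flight of duration $\tau$, and a second quadratic phase send $f$ to $\mathcal D_af+o(1)$ in $\Sigma$. Thus $\mathcal D_a\in\mathcal G$.

**Step 3: $e^{i\partial_1^2/2}\in\mathcal G$.** Take $\kappa=v=0$, $\tau=\varepsilon^2$ and $\ell_1=\varepsilon\to0$.

- If $d\ge2$, take $\ell_2=\varepsilon^{\gamma-1}$ and $\ell_j=1$ for $j\ge3$. Then $\tau\ell_*^2=\varepsilon^{2\gamma}$ and $\prod\ell_j=\varepsilon^\gamma$, so Lemma 10 applies for small $\gamma>0$.
- If $d=1$, then $\epsilon_*=|\lambda|\varepsilon^{2-\sigma}$, so Lemma 10 applies when $\sigma<2$.

In both cases,
$$
f\to_\tau\mathcal D_\ell^{-1}\Phi_\tau(\mathcal D_\ell f)=\exp\Big(\frac{i\tau}2\sum\ell_j^{-2}\partial_j^2\Big)(f+o(1)),
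$$
and the right side tends to $e^{i\partial_1^2/2}f$ in $\Sigma$.

It remains to treat $d=1$ and $\sigma\ge2$. It suffices to show that $f\to_te^{-itH}f$ for all $f\in\Sigma$ and $t>0$. We can then repeat the argument with $e^{-i\tau H}$ in place of $\Phi_\tau$, using Lemma 10 with $\lambda=0$.

Let $\mathcal N_sf=e^{i\lambda s|f|^{2\sigma}}f$ be the flow of the vector field $i\lambda F$. Here $f$ is bounded and $|f|^{2\sigma}\in H^1(\mathbb R)$. Approximating the phase in $H^1$ by test functions, Step 1 gives $f\to_0\mathcal N_sf$.

In this case $F$ is Lipschitz on bounded subsets of $\Sigma$, and $\|e^{-isH}\|_{\Sigma\to\Sigma}\le e^{Cs}$. So, for small $s$, the map $\mathcal N_s\Phi_s$ is $(1+Cs)$-Lipschitz on any given bounded set. By Duhamel's formula, $\mathcal N_s\Phi_sf=e^{-isH}f+o(s)$, uniformly on compact subsets of $\Sigma$. Telescoping along the compact linear orbit gives
$$(\mathcal N_{t/n}\Phi_{t/n})^nf\to e^{-itH}f,$$
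which proves the claim.

**Step 4: the Fourier transform.** Step 3 applies to each coordinate, so $e^{i\Delta/2}\in\mathcal G$. The unitary Fourier transform is
$$\mathcal F=e^{i\pi d/4}\,e^{-i|x|^2/2}\,e^{i\Delta/2}\,e^{-i|x|^2/2}.$$
Hence $\mathcal F$ and $\mathcal F^{-1}=\mathcal F^3$ belong to $\mathcal G$.

**Step 5: reflections.** Let $\mathfrak g$ be the set of bounded operators $B$ on $\Sigma$ such that $e^{itB}\in\mathcal G$ for all $t\in\mathbb R$. It is a real vector space, by the Lie product formula. It is closed under strong limits of sequences, by uniform boundedness and the exponential series.

For $z=(p,y)\in\mathbb R^{2d}$, let $\mathsf W(z)=e^{i(p\cdot x+y\cdot D)}$. These operators are strongly continuous on $\Sigma$, with norm $O(1+|z|)$. We claim that, for all $c\in\mathbb C$,
$$c\,\mathsf W(z)+\bar c\,\mathsf W(-z)=2|c|\cos(p\cdot x+y\cdot D+\arg c)\in\mathfrak g. \tag{18}$$
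For $y=0$ this is Step 1. For $p=0$ it follows by conjugation with $\mathcal F$. For $y\ne0$ and general $p$, choose a real symmetric matrix $\Theta$ with $\Theta y=p$, and use
$$e^{-ix\cdot\Theta x/2}\,(y\cdot D)\,e^{ix\cdot\Theta x/2}=y\cdot D+p\cdot x .$$

Let $g$ be Schwartz with $\|g\|=1$, and let $\Pi_g$ be the $L^2$-orthogonal projection onto $\mathbb Cg$. The Weyl inversion formula [Fol, Chapter 1] reads
$$\Pi_g=(2\pi)^{-d}\int c_g(z)\,\mathsf W(z)\,dz,\qquad c_g(z)=\int\bar g\;\mathsf W(-z)g\,dx .$$
The function $c_g$ is Schwartz, and $c_g(-z)=\overline{c_g(z)}$. Symmetric Riemann sums are sums of operators (18), and they converge strongly on $\Sigma$. So $\Pi_g\in\mathfrak g$, and
$$I-2\Pi_g=e^{i\pi\Pi_g}\in\mathcal G .$$
By density, this holds for every $g\in\Sigma$ with $\|g\|=1$.

Now let $\psi_0,\psi_1\in\Sigma$ have equal mass. After applying a constant phase to $\psi_0$, we may assume that $\langle\psi_0,\psi_1\rangle$ is real. If $\psi_0\ne\psi_1$, the reflection with $g=(\psi_0-\psi_1)/\|\psi_0-\psi_1\|$ maps $\psi_0$ to $\psi_1$. Therefore $\psi_0\to_0\psi_1$.

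**Step 6: prescribed time.** As in [N2], we fill the time by repeated returns. For small $t$, Step 5 gives $\psi_1\to_t\Phi_t\psi_1\to_0\psi_1$. Iterating, $\psi_0\to_{T'}\psi_1$ for every $T'\ge0$.

Given $T$ and $\varepsilon$, choose $s\in(0,T)$ and $\varepsilon'>0$ such that
$$\|\Phi_tf-\psi_1\|_\Sigma<\varepsilon\qquad\text{whenever }0\le t\le2s,\ \|f-\psi_1\|_\Sigma<\varepsilon'.$$
Use $\psi_0\to_{T-s}\psi_1$ with tolerance $\min(s,\varepsilon')$, and extend the control by zero up to time $T$. This proves Proposition 9, and with it Theorem 1. ∎

## 5. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* Let $\varphi$ be a real linear combination of $x_1,\dots,x_d$ and $e^{-|x|^2/2}$. Apply the control potential $\tau^{-1}b(t/\tau)^2\varphi$ on $[0,\tau]$, and let $\tau\to0$.

Lemma 4 holds with $P_2=0$ and $B=K=1$. By (2) and a continuity argument, the nonlinear solution exists on $[0,\tau]$ and differs from the linear one by $O(\tau^{1-2/q})$ in $\Sigma$.

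For Schwartz $f$, the function $\exp(-i\varphi\int_0^{t/\tau}b^2)f$ solves the linear equation with an error $O(\tau)$ in $L^1\Sigma$. The linear propagators are uniformly bounded on $\Sigma$, so they converge strongly to $e^{-i\varphi}$. Thus $e^{-i\varphi}\in\mathcal G$.

Next fix $y\neq0$. Apply Lemma 10 with $\ell_j=1$, $\kappa=0$ and $v=y/\tau$, letting $\tau\to0$ through values with $\tau|v|^2\in4\pi\mathbb Z$. By Galilean invariance,
$$e^{-iv\cdot x}M(\tau)f=(e^{i\tau\Delta/2}f)(\,\cdot-y).$$
So all translations belong to $\mathcal G$. Conjugating the Gaussian phase by them verifies the hypothesis of Proposition 9. ∎

*Proof of Corollary 3.* Conservation of mass shows that $J_*$ is at least the stated infimum.

Conversely, fix $f\in\Sigma$ with $\|f\|=1$, and $\varepsilon>0$. Theorem 1 gives $\alpha\in C_c^\infty(0,T)$ with
$$\langle\psi(T),A\psi(T)\rangle^2<\langle f,Af\rangle^2+\varepsilon .$$
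Adding $\alpha_0\theta(t/s)$ to $\alpha$ gives the required initial value. For small $s$ this preserves the inequality, by continuous dependence. For this fixed control, the penalty terms are $O(\gamma_1+\gamma_2)$. ∎
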